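# Smooth projective schemes of general type over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $g\in\{1,2\}$ and $n\ge 9$ we construct a smooth projective scheme over $\mathbb Z$ birational to the moduli space $M_{g,n}$. Consequently there are smooth projective $\mathbb Z$-schemes of general type in every relative dimension at least $18$. Moreover, the Galois representation of every cuspidal eigenform for $\mathrm{SL}_2(\mathbb Z)$ occurs in the cohomology of a smooth projective $\mathbb Z$-scheme.

## 1. Introduction

Minkowski's theorem says that $\operatorname{Spec}\mathbb Z$ is simply connected. Yamaguchi [Ya] propagates such statements from schemes like $\mathbb P^n_{\mathbb Z}$ and $\overline M_{0,n}$ to complements of horizontal divisors. Behind this subject lies a basic question, attributed to Grothendieck [Ma, p. 242]: *which smooth proper schemes over $\mathbb Z$ exist?*

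The strongest known results are negative. Fontaine and Abrashkin proved that there is no nonzero abelian scheme over $\mathbb Z$. They also proved that a smooth proper $\mathbb Z$-scheme has $h^{p,q}=0$ for $p\ne q$ and $p+q\le3$ [Fo, Ab]. Schröer excluded Enriques surfaces [Sc].

The known examples are flag varieties, toric varieties, Hilbert schemes of rational surfaces, certain Fano threefolds, and schemes built from these [Sc, BMP, IKTT]. All are uniruled. Whether there is an example of nonnegative Kodaira dimension is stated as an open question in [BMP, §1]. The stacks $\overline{\mathcal M}_{g,n}$ are smooth and proper over $\mathbb Z$, but for $g\geq1$ they have wild stabilizers at small primes, which the known resolution methods do not remove.

We answer the question of [BMP] and reach maximal Kodaira dimension.

**Theorem A.** *Let $g\in\{1,2\}$ and $n\ge9$. There is a smooth projective $\mathbb Z$-scheme $X_{g,n}$ such that $X_{g,n}$ and $M_{g,n}$ have a common open subscheme that is dense in every fibre over $\operatorname{Spec}\mathbb Z$.*

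**Corollary B.**

1. *For every $d\ge18$ there is a smooth projective $\mathbb Z$-scheme of relative dimension $d$ whose complex fibre is of general type.*
2. *There is one of relative dimension $11$ and Kodaira dimension $0$. For every $d\ge12$ there is one of relative dimension $d$ and Kodaira dimension $1$.*
3. *If $f$ is a cuspidal eigenform of weight $n+1$ for $\mathrm{SL}_2(\mathbb Z)$, its Galois representation is a subquotient of $H^n(X_{1,n,\overline{\mathbb Q}},\overline{\mathbb Q}_p)$. In particular, Ramanujan's $\Delta$ occurs in $X_{1,11}$, and $h^{11,0}(X_{1,11,\mathbb C})\ne0$.*

The proof introduces a stability condition for pointed reduced curves, which compares the marked points with the differentials. Stable curves have diagonalizable automorphism groups in every characteristic, and singularities of multiplicity at most $4$. Bhargava's parametrization of quartic rings then shows that the moduli stack is resolved by one blow-up. Stable limits are the minima of a convex function, and the same inequality gives projectivity. Bergh's destackification theorem finishes the proof.

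Several ideas come from earlier work. Replacing subcurves by singularities follows Smyth [Sm] in genus one and Battistella [Ba] in genus two, both with small primes inverted; see [RSW] for a tropical interpretation. Lekili and Polishchuk [LP] observed in genus one that enough marked points kill the extra vector fields in characteristics $2$ and $3$. We use canonical parameters as in Polishchuk [Po], and Kollár's approach to projectivity [Ko].

## 2. A stability condition

Fix $g\in\{1,2\}$, $n\ge9$ and $\alpha=\sqrt5$. We use only that $\alpha$ is irrational, $2<\alpha<5/2$, and $4\alpha<n$.

In this section $C$ is a reduced connected projective curve of arithmetic genus $g$ over an algebraically closed field $k$. Put $V=H^0(C,\omega_C)$, a $g$-dimensional space of meromorphic differentials on the normalization. We need two elementary facts.

First, a reduced connected projective curve of genus $0$ is a tree of copies of $\mathbb P^1$, meeting like coordinate axes. Local sections of its dualizing sheaf have at most simple poles. If it is reducible, it has at least two *leaves*, that is, components containing exactly one singular point.

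Second, counting with multiplicity,

$$\text{a nonzero }\eta\in V\text{ has at most }2g-2\le2\text{ isolated zeros on }C^{\rm sm}.\tag{1}$$

Indeed, let $C'$ be the union of the components on which $\eta\neq0$, and let $Z$ be the divisor of these zeros. Then $\eta$ embeds $\mathcal O_{C'}(Z)$ in $\omega_{C'}$, so $\deg Z\le-2\chi(\mathcal O_{C'})\le2g-2$.

A **line** is an irreducible component $L$ with $L\cap C^{\rm sm}\cong\mathbb A^1$. For a set $I$ of lines, let $\rho(I)$ be the rank of the restriction of $V$ to their union.

Let $D\subset C^{\rm sm}$ be a finite set meeting every component. At each $q\in D$ choose a parameter $t$, taking an affine coordinate if $q$ lies on a line. Write
$$\eta=\sum_{j\ge1}a_{q,j}(\eta)\,t^{j-1}dt .$$
The functionals $a_{q,j}$ span $V^*$. If $q$ is on a line, almost all of them vanish. A **basis** is a set $B$ of $g$ pairs $(q,j)$ whose functionals form a basis of $V^*$.

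On the cone $\Theta=\{s\in\mathbb R^D: s_q\ge0\text{ unless }q\text{ lies on a line}\}$ define
$$\mu(s)=\min_B\sum_{(q,j)\in B}js_q,\qquad
\ell(s)=\sum_q\max(s_q,0)+\sum_{\text{lines }L}\min\Bigl(0,\max_{q\in L}s_q\Bigr),$$
and put $\varphi=\ell-\alpha\mu$. Both $\mu$ and $\ell$ are nondecreasing in each variable, and are linear with integer coefficients on the cones of a finite rational fan.

Let $R_s(u)$ be the rank of $\{a_{q,j}:js_q\le u\}$. The greedy algorithm for a basis of minimal weight gives
$$\mu(s)=\int_0^\infty\bigl(g-R_s(u)\bigr)du-\int_0^\infty R_s(-u)\,du.\tag{2}$$
In particular $\mu$ does not depend on the chosen parameters.

**Lemma 2.1.** *The following are equivalent.*

1. *$\varphi\ge0$ on $\Theta$.*
2. *$\varphi>0$ on $\Theta\setminus\{0\}$.*
3. *Both of the following hold:*
   - **(A)** *$\alpha\mu(s)\le\sum_qs_q$ for all $s\ge0$;*
   - **(B)** *$|I|\le2\rho(I)$ for every set $I$ of lines.*

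We call $(C,D)$ **stable** if these conditions hold.

*Proof.* Clearly 2 implies 1.

*3 implies 2.* Write $s=s^++s^-$, with $s^+=\max(s,0)$ and $s^-=\min(s,0)$. By (2), $\varphi(s)=\varphi(s^+)+\varphi(s^-)$.

By (A), the zero set of $\varphi$ in the positive orthant is a union of rational cones. It has no nonzero rational point, because $\alpha$ is irrational. Hence $\varphi(s^+)>0$ unless $s^+=0$.

Put $\tau_L=\max_{q\in L}|s^-_q|$. Then $\ell(s^-)\ge-\sum\tau_L$. By (2) and (B),
$$-\mu(s^-)\ge\int_0^\infty\rho(\{L:\tau_L\ge u\})\,du\ge\tfrac12\sum\tau_L .$$
Since $\alpha>2$, we get $\varphi(s^-)>0$ unless $s^-=0$.

*1 implies 3.* Condition (A) is immediate. Suppose that $I$ is a minimal set violating (B). Put $\rho=\rho(I)$, so that $|I|=2\rho+1$. We claim that on each $L\in I$, with affine coordinate $z_L$, every $\eta\in V$ is a constant multiple of $dz_L$. Granting this, let $s=-1$ at the points on these lines and $s=0$ elsewhere. Then $\varphi(s)=\alpha\rho-2\rho-1<0$, a contradiction.

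To prove the claim, let $\mathfrak n=\bigoplus_{L\in I}z_L^{-1}k[[z_L^{-1}]]$. Let $\mathfrak a\subset\mathfrak n$ be the annihilator of $V$ under the residue pairing. It has codimension $\rho$ and contains a power of $\mathfrak n$. The claim says that $\mathfrak a\supset\mathfrak n^2$.

Extend $f\in\mathfrak n$ by zero to the other branches at singular points. By duality, $f\in\mathfrak a$ exactly when its class in $H^1(C,\mathcal O_C)$ vanishes. This means that $f-c\in\prod_{P\text{ singular}}\widehat{\mathcal O}_{C,P}$ for some locally constant function $c$ on the normalization. As $f$ vanishes above all singular points and $C$ is connected, $c$ must be constant. So $\mathfrak a=\mathfrak n\cap\prod_P\widehat{\mathcal O}_{C,P}$ is closed under multiplication.

Let $H$ be the image of $\mathfrak a$ in $\mathfrak n/\mathfrak n^2=k^I$. If $H$ has codimension $\rho$, we are done. Otherwise either $H=k^I$, or $\rho=2$ and $H$ is the hyperplane defined by some $\eta\ne0$ with $\eta|_L=c_L\,dz_L$. In the latter case, any three of the five lines have rank $2$ by minimality, so at least three $c_L$ are nonzero.

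In both cases, for each $L$ there are $h,h'\in H$ whose supports meet exactly in $\{L\}$. The products $h^{j-1}h'$ show that $\mathfrak n^j\subset\mathfrak a+\mathfrak n^{j+1}$ for all $j\ge2$. Thus $\mathfrak n^2\subset\mathfrak a$. ∎

**Lemma 2.2.** *If $(C,D)$ is stable, then $|D|\ge2g+1$, and every nonzero $\eta\in V$ is nonzero at two or more points of $D$.*

*Proof.* For $s=(1,\dots,1)$ we have $\mu(s)\ge g$, so (A) gives $|D|>2g$.

Given $\eta\ne0$, put $s_q=1/(1+\operatorname{ord}_q\eta)$, with $s_q=0$ if $\eta$ vanishes identically near $q$. Then $a_{q,j}(\eta)=0$ whenever $js_q<1$, so $\mu(s)\ge1$. If $\eta$ is nonzero at no more than one point of $D$, then (1) gives $\sum s_q\le1+\frac12+\frac12<\alpha$. This contradicts (A). ∎

**Lemma 2.3.** *Every point of a stable curve has multiplicity at most $2g$. If one point has multiplicity $4$, all other singular points are nodes.*

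*Proof.* Let $P$ be singular, with completed local ring $(\mathcal O,\mathfrak m)$ and $b$ branches. Let $\widetilde{\mathcal O}$ be the normalization and $\widetilde{\mathfrak m}$ its radical. Put
$$\gamma=\dim\widetilde{\mathfrak m}/\mathfrak m=\dim\widetilde{\mathcal O}/\mathcal O-b+1.$$
Normalize $C$ at $P$ only. Let $Y_a$ be the connected components of the result, of genus $g_a$ and with $b_a$ points over $P$. Then
$$g=\gamma+\sum_a(g_a+b_a-1).$$

If $g_a=0$, every leaf of $Y_a$ contains a point over $P$, since otherwise it would be a line with $\rho=0$. Hence if $(g_a,b_a)=(0,1)$, then $Y_a$ is irreducible and gives a line of $C$. Call its branch *terminal*. For all other $a$ we have $b_a\le2(g_a+b_a-1)$, so at most $2(g-\gamma)$ branches are not terminal.

Let $e_1,\dots,e_b$ be the multiplicities of the branches, and put $e=\sum(e_i-1)$. Let $I$ be the set of terminal branches of multiplicity one, and define $\mathfrak n$ for $I$ as in Lemma 2.1. Then $\mathfrak n\subset\mathfrak m\widetilde{\mathcal O}$, and $V$ annihilates $\mathfrak n\cap\mathfrak m$. Therefore
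$$\rho(I)\le\dim\mathfrak m\widetilde{\mathcal O}/\mathfrak m=\gamma-e.$$
The branches with $e_i>1$ have total multiplicity at most $2e$. By (B),
$$\sum e_i\le2e+2(\gamma-e)+2(g-\gamma)=2g.$$

Equality forces $(g_a,b_a)=(0,2)$ for every nonterminal $Y_a$. Such a curve has at most two leaves, so it is a nodal chain. ∎

## 3. The moduli stack

Let $\mathcal V_n$ be the stack over $\mathbb Z$ of flat projective families $\pi:\mathcal C\to S$ of curves as in §2, with sections $p_1,\dots,p_n$ in the smooth locus such that $\sum p_i$ is ample. **The sections may coincide.** On every fibre, $(2g+1)\sum p_i$ is very ample and nonspecial [CFHR]. The Hilbert scheme construction therefore shows that $\mathcal V_n$ is algebraic and of finite type, with affine diagonal. The sheaf $\pi_*\omega_\pi$ is locally free of rank $g$ and commutes with base change.

A geometric point is *stable* if $(C,\{p_1,\dots,p_n\})$ is stable. A smooth curve with $n$ distinct points is stable. Indeed, each point supports a basis with $\sum j\le4$, so $\mu(s)\le4\min s_q$.

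**Proposition 3.1.** *The stable locus is open in $\mathcal V_n$. Only finitely many functions $\varphi$ occur.*

*Proof.* Consider a family over an integral base. After shrinking and a finite cover, it has a simultaneous normalization. We may also assume that the components, the points over the singularities, the coincidences among sections and the ranks in (2) are constant. Only finitely many ranks matter, by (1). Noetherian induction gives the finiteness assertion and constructibility.

It remains to treat a family $\mathcal C$ over a complete discrete valuation ring with stable special fibre. We extend the ring as needed.

For (A), choose one section through each marked point of the special fibre. A basis on the special fibre remains a basis on the generic fibre. So if $s\ge0$ and $s'$ is its restriction to the chosen sections, then $\alpha\mu_{\rm gen}(s)\le\alpha\mu_{\rm sp}(s')\le\sum s_q$.

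For (B), let $L$ be a line of the generic fibre. Let $\widetilde L$ be the normalization of its closure, with its section $\infty$. The surface $\mathcal C$ is Cohen–Macaulay, so the conductor of its normalization is a divisorial ideal of the normalization. Its zero locus is horizontal, since the special fibre is reduced. Hence $\widetilde L\setminus\infty\to\mathcal C$ is an open immersion.

The special fibre of $\widetilde L$ is reduced and connected of genus $0$. Some component of it becomes $\mathbb A^1$ after removing $\infty$ and the singular points. This gives a line $L_0$ of the special fibre of $\mathcal C$, and distinct $L$ give distinct $L_0$. Differentials vanishing on a set $I$ of lines specialize to differentials vanishing on $I_0$. Thus $|I|=|I_0|\le2\rho(I_0)\le2\rho(I)$. ∎

Let $Q$ be the $\mathbb Z$-scheme of $2\times4$ matrices of rank at most one. It is the cone over $\mathbb P^1\times\mathbb P^3$. It is normal and flat over $\mathbb Z$, and its blow-up along the vertex is smooth over $\mathbb Z$.

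**Proposition 3.2.** *Let $\mathcal O$ be a completed local ring of a stable curve over $k=\overline{\mathbb F}_p$. It has a versal deformation over $W(k)$ whose base is either formally smooth, or formally smooth over the completion $\widehat Q$ at the vertex. The second case requires multiplicity $4$.*

*Proof.* Let $d\le4$ be the multiplicity. For general $x\in\mathfrak m$, the ring $\mathcal O$ is free of rank $d$ over $k[[x]]$, and $\mathcal O[1/x]$ is étale over $k((x))$. Choose a basis starting with $1$.

For an Artin local $W(k)$-algebra $A$ with residue field $k$, let $F(A)$ be the set of lifts of the multiplication table to $A[[x]]$. The map $F\to\operatorname{Def}_{\mathcal O}$ is formally smooth, since $x$ and the basis lift to any deformation. For $d\le3$, multiplication tables form an affine space (see [Wo, §2]), so there are no obstructions.

Let $d=4$. Unique translations of the three other basis vectors normalize a table by $c_{12}^1=c_{12}^2=c_{13}^1=0$, and we restrict $F$ to normalized tables. These form a closed subscheme $N\subset\mathbb A^{15}$, with coordinates the remaining $c_{ij}^l$ for $l\geq1$. Associativity expresses the $c_{ij}^0$ as quadratic forms in these coordinates.

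Bhargava attaches a table to each pair of ternary quadratic forms ([Bh, §3]; see [Wo, §5] for arbitrary rings). Its fifteen coordinates are an invertible integral linear transform of the $2\times2$ minors of the $2\times6$ coefficient matrix. So $N$ contains the affine Plücker cone $G$ over $\mathrm{Gr}(2,6)$ as a closed subscheme.

The locus of étale algebras in $N$ is smooth over $\mathbb Z$ and irreducible of relative dimension $9$. The integral scheme $G$ has the same dimension and meets this locus, so it is the closure of this locus. Since $A[[x]]\subset A((x))$, all our tables are points of $G$. Write $w_{ij}$, for $1\le i<j\le6$, for their Plücker coordinates.

Over $k$, the $w_{ij}$ are not all divisible by $x^2$. Otherwise, dividing the three basis vectors by $x^2$ would give an overring, so $\dim\widetilde{\mathcal O}/\mathcal O\ge6$. Then $\gamma\ge3$ in Lemma 2.3, contrary to $\gamma\le g$.

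If some $w_{ij}$ is a unit, we are in the smooth locus of $G$, and there are no obstructions. Otherwise we may assume that $w_{12}$ has order one. As in [Dr], Weierstrass division gives unique expressions over $A$:
$$w_{12}=(x-a)u,\qquad w_{ri}=c_{ri}+(x-a)v_{ri}\quad(r=1,2;\ 3\le i\le6).$$
Here $a,c_{ri}\in\mathfrak m_A$ and $u$ is a unit. The relations
$$w_{12}w_{ij}=w_{1i}w_{2j}-w_{1j}w_{2i}$$
can be solved for the remaining $w_{ij}$ exactly when the $2\times2$ minors of $(c_{ri})$ vanish. Since $w_{12}$ is a nonzerodivisor, the solution is unique and satisfies all Plücker relations. Thus $F=\widehat Q\times F_0$, where $F_0$ parametrizes the unconstrained data $a,u,v_{ri}$.

Choose a finite-dimensional linear subspace $F_1\subset F_0$ such that $\widehat Q\times F_1\to\operatorname{Def}_{\mathcal O}$ is surjective on tangent spaces. A point of $\widehat Q\times F_1$ lifts along a small extension whenever its image does. Hence this map is formally smooth. ∎

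Deformations of a reduced curve are formally smooth over those of its singularities, and smooth marked points deform freely. By Lemma 2.3 and Proposition 3.2, the stable locus is therefore formally locally smooth over $\mathbb Z$ or over $Q$. In particular it is normal.

Let $\mathcal X$ be the connected component of the stable locus containing $M_{g,n}$. It is irreducible, with $M_{g,n}$ as a dense open substack.

**Canonical parameters.** Let $q_1,\dots,q_m$ be the distinct marked points of a stable curve. For a set $J$ of indices write $q_J=\sum_{j\in J}q_j$. By Lemma 2.2, for each $i$ we can choose

- a set $J_i\not\ni i$ of $g$ indices such that $V\to\bigoplus_{j\in J_i}\omega_C|_{q_j}$ is an isomorphism, and
- an index $l_i\notin J_i\cup\{i\}$.

Then $\mathcal O(q_{J_i}-q_{l_i})$ has no cohomology. A nonzero tangent vector at $q_i$ therefore determines a unique function
$$f_i\in H^0\bigl(\mathcal O(q_i+q_{J_i}-q_{l_i})\bigr)$$
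with that polar part at $q_i$. We call $1/f_i$ the *canonical parameter*. The construction commutes with base change in any family where the $q_i$ are disjoint and these evaluation maps are isomorphisms.

**Proposition 3.3.** *The automorphism group scheme of a stable curve is diagonalizable.*

*Proof.* Consider its map to $\mathbb G_m^m$, given by the action on the tangent lines at the $q_i$. An element of the kernel, over any $k$-algebra, fixes the canonical parameters. It therefore acts trivially on the formal neighbourhood of $D$. As $D$ meets every component, it acts trivially on each $H^0(\mathcal O(ND))$, and hence on the curve. So the group scheme is a subgroup of a torus. ∎

## 4. Properness

**Proposition 4.1.** *The stack $\mathcal X$ is proper over $\mathbb Z$.*

*Proof.* It suffices to check the valuative criteria with generic point in the dense open substack $M_{g,n}$. Let $R$ be a complete discrete valuation ring with algebraically closed residue field, fraction field $K$ and valuation $v$. Let $(C,p_1,\dots,p_n)$ be a smooth curve over $K$ with distinct points. A *model* is an extension to an $R$-point of $\mathcal V_n$; its total space is normal.

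We show that, after finite extension of $K$, there is exactly one stable model. Isomorphisms extending the identity of $C$ are unique and therefore descend. We extend $K$ freely, without renormalizing $v$.

**Step 1: a convex function.** We may assume that the minimal regular model $\mathcal C_0$ is semistable. The sections $p_i$ lie in its smooth locus. At each closed point they meet, choose a relative formal coordinate $t$, and put $t_i=t-t(p_i)$.

Take one ray $[0,\infty)$ for each $i$. If $p_i$ and $p_{i'}$ have the same reduction, glue their rays along $[0,v(t_i(p_{i'}))]$. This gives a metric forest. For $r\in\mathbb R_{\ge0}^n$, let $z_i$ be the point at height $r_i$ on ray $i$. Let $\Lambda(r)$ be the length of the union of the initial segments $[0,z_i]$.

The function $\Lambda$ is convex. Indeed, order the indices, and let $e_i$ be the height at which ray $i$ leaves the earlier rays, with $e_i=0$ if it misses them. Then $\Lambda(r)\ge\sum\max(r_i-e_i,0)$, with equality if the $r_i$ are in decreasing order. So $\Lambda$ is a maximum of convex functions.

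Expand differentials on $C$ as $\sum_j a_{i,j}t_i^{j-1}dt_i$, and fix a basis of $H^0(C,\Omega^1)$. For a set $B$ of $g$ pairs $(i,j)$, let $\det_B$ be the corresponding determinant of coefficients. Put
$$c(r)=\min_B\Bigl(v({\det}_B)+\sum_{(i,j)\in B}jr_i\Bigr),\qquad\Psi=\Lambda-\alpha c.$$
Changing the basis only adds a constant. For a basis of $H^0(\mathcal C_0,\omega)$ all coefficients are integral, so finitely many $B$ suffice, by Dickson's lemma.

Thus $\Psi$ is convex, and affine on the cells of a finite rational polyhedral decomposition. We have $\Lambda(r)\ge\sum r_i-O(1)$ and $c(r)\le4\min r_i+O(1)$. Since $4\alpha<n$, the function $\Psi$ attains its minimum, and does so at a rational point.

Call $r$ *admissible* if $z_i\notin[0,z_{i'})$ for all $i,i'$. We show that some rational minimizer is admissible. For rational $r$, choose $\varpi_i\in K$ with $v(\varpi_i)=r_i$. Say that $\eta$ is *integral at $z_i$* if
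$$\eta\in R[[t_i/\varpi_i]]\,d(t_i/\varpi_i).$$
This condition depends only on the point $z_i$ of the forest. Moreover,

$$\text{if }z_i\in[0,z_{i'})\text{ and }\eta\text{ is integral at }z_i,\text{ then it is integral at }z_{i'}\text{ with zero reduction.}\tag{3}$$

The number $c(r)$ is the valuation of the determinant of the lattice spanned by the functionals $\varpi_i^ja_{i,j}$. This lattice is dual to the lattice of differentials integral at all $z_i$. So in the situation of (3), replacing $r_{i'}$ by $r_i$ preserves $c$ and does not increase $\Lambda$. Finitely many such replacements give an admissible minimizer.

**Step 2: the models.** Let $r$ be rational. Blow up $\mathcal C_0$ repeatedly at the reduction of each section $p_i$, until height $r_i$ is reached, performing shared blow-ups only once. The resulting surface $\mathcal C_r'$ is regular and semistable. Its exceptional curves correspond to the points of $\bigcup(0,z_i]$ with height in $v(K^\times)$.

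Let $Z_i$ be the curve corresponding to $z_i$. If $r_i=0$, this means the component of $\mathcal C_0$ met by $p_i$. Contract all components other than the $Z_i$ [BLR, §6.7], and call the resulting normal surface $\mathcal C_r$. Its special fibre is reduced.

If $r$ is admissible, $\mathcal C_r$ is a model, with formal parameter $t_i/\varpi_i$ along $p_i$. No $(-1)$-curve is contracted, so the contraction creates no new smooth points. Hence the lines of the special fibre are exactly the $Z_i$ with $r_i>0$, and $t_i/\varpi_i$ reduces to an affine coordinate on them.

Conversely, every model is some $\mathcal C_r$. Its minimal resolution dominates $\mathcal C_0$, and the blow-ups along $p_i$ define $r_i$. Its components are then the $Z_i$, and a normal model is determined by its components.

If the model is stable, $r$ is admissible. Otherwise choose $z_i\in[0,z_{i'})$ with $z_{i'}$ as high as possible. Then $Z_{i'}$ is a line. All differentials vanish on it by (3), contradicting (B).

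**Step 3: the derivative.** Let $r$ be admissible and rational. Let $\ell,\mu,\varphi$ be the functions of the special fibre $(C_k,D)$ of $\mathcal C_r$. Take $s\in\mathbb R^n$ with $s_i\ge0$ whenever $r_i=0$. For $q\in D$, let $\overline s_q$ and $\underline s_q$ be the maximum and minimum of the $s_i$ for which $p_i$ reduces to $q$.

The points of $D$ correspond to the upward directions of the forest at the $z_i$. The lines correspond to the downward directions. Hence, for small $\varepsilon>0$,
$$\Lambda(r+\varepsilon s)-\Lambda(r)=\varepsilon\,\ell(\overline s).$$

Now compute $c$ with a basis of $H^0(\mathcal C_r,\omega)$. The functionals $\varpi_i^ja_{i,j}$ are integral and reduce to the $a_{q,j}$. So the terms attaining the minimum $c(r)=0$ are exactly those that reduce to bases. Hence
$$c(r+\varepsilon s)-c(r)=\varepsilon\,\mu(\underline s).$$

The derivative of $\Psi$ in the direction $s$ is therefore
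$$\ell(\overline s)-\alpha\mu(\underline s)\ \ge\ \max\bigl(\varphi(\overline s),\varphi(\underline s)\bigr),$$
with equality when $\overline s=\underline s$.

If $r$ minimizes $\Psi$, it follows that $\varphi\ge0$, so $\mathcal C_r$ is stable. This proves existence. If $\mathcal C_r$ is stable, the derivative is positive for every $s\ne0$, by Lemma 2.1. Then $r$ is the unique minimizer of the convex function $\Psi$. This proves uniqueness. ∎

The diagonal of $\mathcal X$ is affine and proper, hence finite. By Proposition 3.3, $\mathcal X$ is a tame stack.

## 5. Projectivity

Let $\mathcal Y\to\mathcal X$ be the Fulton–MacPherson modification [FM]. It blows up the strict transforms of the loci where the points indexed by $A\subset\{1,\dots,n\}$ coincide, in order of decreasing $|A|\ge2$. It replaces coincident marked points by Deligne–Mumford stable rational tails.

Since marked points deform freely, these loci are locally linear diagonals in a smooth factor. Thus $\mathcal Y$ is proper and tame, and is again formally locally smooth over $\mathbb Z$ or over $Q$.

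Let $\delta_A$ be the boundary divisors. Pull back $\kappa_i=p_i^*\omega_\pi$ and $\lambda=\det\pi_*\omega_\pi$ from $\mathcal X$. The divisor $p_i=p_j$ pulls back to $\Delta_{ij}=\sum_{A\ni i,j}\delta_A$. The cotangent classes of the curve with tails are $\psi_i=\kappa_i+\sum_{A\ni i}\delta_A$.

Call integral combinations of $\lambda,\kappa_i,\delta_A$ *tautological*. Consider the real class
$$M=\sum_i\kappa_i+\sum_A(|A|-1)\delta_A-\alpha\lambda=\sum_i\psi_i-\sum_A\delta_A-\alpha\lambda.$$
In the next two lemmas we work over $k=\overline{\mathbb F}_p$.

**Lemma 5.1.** *For each tautological class $T$ there is a constant $C_T$ such that $|\deg_ST|\le C_T\deg_SM$ for all maps from smooth connected projective curves $S$ to $\mathcal Y_k$.*

*Proof.* First suppose that the marked points are distinct on the generic fibre of the associated family $\mathcal C\to S$ in $\mathcal X$. We may pass to finite covers of $S$. So assume that the normalized components of the geometric generic fibre, and their points over the singularities, are defined over $k(S)$. Assume also that those of positive genus have semistable reduction.

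Put $x_i=\deg\kappa_i$. Lines and the functions $\ell,\mu,\varphi$ refer to the geometric generic fibre. We prove three inequalities.

*(i) If $p_i$ is not on a line, then $x_i\ge0$.*

Suppose that its normalized component has positive genus. On the minimal regular model, sections have nonpositive self-intersection, because the relative dualizing sheaf is nef (see [Sz]). Blowing up only lowers self-intersection. Hence $-x_i\le0$.

Otherwise the normalized component is $\mathbb P^1$, with at least two points over singularities. Choose a coordinate $u$ with its zero and pole at two of them, and with $u(p_i)=1$. Near the section $p_i$ the family is smooth and the divisor of $u$ is vertical, so $u$ is a unit there. Thus $du$ gives a nonzero regular section of $\kappa_i$.

*(ii) If $p_i$ and $p_j$ are different points on one line, then $x_i+\deg\Delta_{ij}\ge0$.*

Let $z$ be an affine coordinate on the line, and put $z_i=z(p_i)$. Fix a point of $S$, with uniformizer $\varpi$ and valuation $v$. Near $p_i$ we have
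$$z-z_i=\varpi^e t\tag{4}$$
for some integer $e$ and some relative parameter $t$. If $p_j$ misses $p_i$ in this fibre, then $v(z_i-z_j)\le e$. If they meet, then $v(z_i-z_j)-e$ is their intersection multiplicity. So $dz/(z_i-z_j)$ is a nonzero regular section of $\kappa_i(\Delta_{ij})$.

*(iii) We have $\deg\lambda\le\mu(x)$.*

By (i), $x\in\Theta$. Choose a basis $B$ greedily, ordering pairs by the weight $jx_q$ and breaking ties by increasing $j$. If $(q,j)\in B$ and $q$ is not on a line, every $a_{q,j'}$ with $j'<j$ lies in the span of earlier members of $B$. So $\det_B$ depends only on the first-order part of the parameter at such a point $q$. On lines we use affine coordinates.

Thus $\det_B$ defines a nonzero rational section of $\lambda^{-1}\otimes\bigotimes_{(q,j)\in B}\kappa_q^{\otimes j}$. It is regular, since at every point of $S$ it can be computed with relative parameters, using (4) on lines. This proves (iii).

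On each line, join a point with maximal $x_i$ to each of the other marked points. The resulting graph is a forest, so at most $|A|-1$ of its edges lie in any set $A$. All $\deg\delta_A$ are nonnegative. Together with (i) and (ii), this gives
$$\sum_ix_i+\sum_A(|A|-1)\deg\delta_A\ \ge\ \sum_ix_i+\sum_{\text{edges }ij}\deg\Delta_{ij}\ \ge\ \ell(x).$$
By (iii) and Lemma 2.1,
$$\deg M\ge\varphi(x)\ge\varepsilon\|x\|.$$
Here $\varepsilon>0$ is uniform, because only finitely many $\varphi$ occur. Finally, in the identity
$$\sum_A(|A|-1)\deg\delta_A+\alpha\bigl(\mu(x)-\deg\lambda\bigr)=\deg M-\sum_ix_i+\alpha\mu(x),$$
every term on the left is nonnegative. This bounds $\deg\delta_A$ and $|\deg\lambda|$ by multiples of $\deg M$. The argument applies to any family of stable curves with at most $n$ generically distinct points.

In general, cut the family at the nodes attaching the maximal rational tails of the generic fibre. We obtain a family of the kind just treated, together with maps from $S$ to spaces $\overline M_{0,m}$. Along a cut node, the corresponding boundary class restricts to minus the sum of the two cotangent classes. Every other $\delta_A$ restricts to a boundary class of one piece, or to zero.

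Hence $\deg M$ is the sum of $\deg M$ for the first piece and $\deg(\sum\psi-\delta)$ for the tails. All tautological degrees are combinations of those of the pieces, with bounded coefficients. On $\overline M_{0,m}$ the class $\sum\psi-\delta=K+\delta$ is ample [KT], so it bounds every divisor class there. The lemma follows. ∎

Let $Y$ be the coarse space of $\mathcal Y$. It is a proper algebraic space over $\mathbb Z$, and a power of any line bundle on $\mathcal Y$ descends to it.

**Lemma 5.2.** *On every positive-dimensional integral closed subspace of $Y_k$, some tautological class is big.*

*Proof.* Some combination of the $\delta_A$ is relatively ample for $\mathcal Y\to\mathcal X$. So it suffices to treat an integral closed subspace $Z$ of the coarse space of $\mathcal X_k$, using $\lambda$, $\kappa_i$ and $\Delta_{ij}$.

Choose a normal projective variety $S\to\mathcal X_k$ that is generically finite and surjective over $Z$. Let $q_1,\dots,q_m$ be the generically distinct sections, and let $D$ be their sum. Choose $J_i,l_i$ as in §3 for the generic fibre. The locus where two $q_i$ meet, or where one of the evaluation maps degenerates, is the support of an effective tautological divisor $E$.

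Let $P\to S\setminus E$ be the $\mathbb G_m^m$-torsor of nonzero tangent vectors at the $q_i$. Over $P$ we have canonical parameters. For $N\ge1$ we also have isomorphisms
$$\pi_*\mathcal O(ND)\xrightarrow{\ \sim\ }\pi_*\bigl(\mathcal O(ND)/\mathcal O(q_{J_1}-q_{l_1})\bigr).$$
Powers of the canonical parameters thus give a basis of the filtered algebra $\bigcup_N\pi_*\mathcal O(ND)$. Its structure constants are functions on $P$, homogeneous for the torus.

These constants determine the curve, as the Proj of the Rees algebra. They also determine the points and tangent vectors, through the basis elements with double and triple poles. Since automorphism groups are finite, the structure constants generate a field of transcendence degree $\dim P=\dim Z+m$.

It follows that ratios of polynomials of equal weight in these constants generate a field of transcendence degree $\dim Z$. So the sections of one combination $T$ of the $\kappa_i$ over $S\setminus E$ define a generically finite rational map. Then $T+aE$ is big for large $a$. ∎

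**Proposition 5.3.** *The space $Y$ is a projective $\mathbb Z$-scheme.*

*Proof.* The constants in Lemma 5.1 can be chosen independently of $p$. They depend only on the finitely many functions $\varphi$ and on the $\mathbb Z$-schemes $\overline M_{0,m}$.

Replace $\alpha$ in $M$ by a sufficiently close rational number, obtaining a rational class $M'$. By Lemma 5.1, for every tautological $T$ and all small $\varepsilon\ge0$, the class $M'-\varepsilon T$ is nef on each closed fibre. By Lemma 5.2, $M'$ is therefore nef and big on every positive-dimensional integral closed subspace of a geometric closed fibre.

The Nakai–Moishezon criterion for proper algebraic spaces [Ko, Theorem 3.11] shows that $M'$ is ample on every closed fibre. Since $Y$ is proper, $M'$ is ample over $\mathbb Z$. ∎

## 6. Proofs of the main results

We use the following theorem of Bergh [Be, Theorem 1.2].

> Let $\mathcal Z$ be a smooth algebraic stack of finite presentation over a quasi-compact scheme, with finite inertia and diagonalizable stabilizers. There is a finite sequence of blow-ups in smooth centres of positive codimension, and root constructions along smooth divisors, after which the coarse space is smooth over the base.

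**Proof of Theorem A.** Blow up the reduced nonsmooth locus of $\mathcal Y\to\operatorname{Spec}\mathbb Z$. In the local charts this is the blow-up of the vertex of $Q$. The result $\mathcal Z$ is therefore smooth and proper over $\mathbb Z$. It is representable over $\mathcal X$, so it has finite inertia and diagonalizable stabilizers.

Apply Bergh's theorem, and let $X_{g,n}$ be the resulting coarse space. It is smooth over $\mathbb Z$. A blow-up induces a projective morphism on coarse spaces, and a root construction leaves the coarse space unchanged. So $X_{g,n}$ is a projective $\mathbb Z$-scheme, by Proposition 5.3.

The stack $\mathcal Z$ contains $M_{g,n}$ as an open subscheme; for $n>2g+2$ there are no automorphisms. Removing the images of Bergh's centres leaves an open subscheme common to $M_{g,n}$ and $X_{g,n}$ that meets every fibre. The generic fibre of $X_{g,n}$ is geometrically irreducible. By smoothness and properness, so is every fibre. The common open subscheme is therefore dense in every fibre. ∎

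**Proof of Corollary B.** The variety $M_{2,n}$ has dimension $n+3$ and is of general type for $n\ge15$ [Sw, BM]. The variety $M_{1,n}$ has dimension $n$. Its Kodaira dimension is $0$ for $n=11$ and $1$ for $n\ge12$ [BF]. This proves 1 and 2.

For 3, Deligne's representation $\rho_f$, in its cohomological normalization, occurs in $H^n(\overline{\mathcal M}_{1,n,\overline{\mathbb Q}},\overline{\mathbb Q}_p)$ [CF]. It is irreducible, with Hodge–Tate weights $0$ and $n$.

Let $U$ be a dense open subvariety common to $M_{1,n,\mathbb Q}$ and $X_{1,n,\mathbb Q}$. The kernel of restriction to $U$ is spanned by Gysin images from the complement, whose Hodge–Tate weights lie in $[1,n-1]$. So $\rho_f$ occurs in the lowest weight part $W_nH^n(U_{\overline{\mathbb Q}})$. This part is the image of $H^n$ of any smooth projective compactification of $U$, in particular of $X_{1,n,\overline{\mathbb Q}}$. ∎

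**Remark.** The construction does not address genus $g\ge3$, where the multiplicity bound no longer reduces the deformation theory to quartic algebras. It also does not decide whether a connected smooth proper $\mathbb Z$-scheme can have nontrivial étale fundamental group.
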